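\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddj}{\dot\Delta_j}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Stability of the Einstein--de Sitter universe]{The sharp stability
threshold of the Einstein--de Sitter universe for the Euler--Poisson system
in the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

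\begin{abstract}
The Einstein--de Sitter universe is the homogeneous expanding solution of
the gravitational Euler--Poisson system that models the matter dominated
era. For a polytropic gas with exponent $1<\gamma<4/3$, its relativistic
version was recently shown to be stable on the torus. We consider the
Newtonian problem in $\R^3$, where Jeans unstable waves are present at all
times, and prove that the threshold is $\gamma=6/5$. If $1<\gamma<6/5$, the
solution is nonlinearly stable at critical Besov regularity, without
symmetry or irrotationality, under an optimal condition on the low
frequencies. For localized data we identify the asymptotic profile of the
density. If $6/5\leq\gamma<4/3$, the solution is nonlinearly unstable under
smooth compactly supported perturbations with no mass and no momentum. For
$\gamma>6/5$ any small vortex triggers the instability, although it decays
in the linear theory. The proofs rest on one time-weighted inequality, in
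which the boundary between low and high frequencies moves with the Jeans
length.
\end{abstract}
\maketitle

\section{Introduction}
Newtonian cosmology describes the matter in the universe as a
self-gravitating gas (see \cite{P}). For a polytropic gas, the equations of
motion form the Euler--Poisson system
\begin{equation}\label{EP}
\left\{\begin{array}{l}
\partial_t\varrho+\dv(\varrho u)=0,\\
\partial_t(\varrho u)+\dv(\varrho u\otimes u)+\nabla(P_0\varrho^\gamma)
=-\varrho\nabla\Phi,\\
\Delta\Phi=4\pi\varrho.
\end{array}\right.
\end{equation}
The density $\varrho>0$, the velocity $u$ and the potential $\Phi$ depend on
$t>0$ and $X\in\R^3$, and $P_0>0$, $\gamma>1$ are constants. System
\eqref{EP} has the solution
\begin{equation}\label{EdS}
\bar\varrho=\frac1{6\pi t^2},\qquad \bar u=\frac{2X}{3t},\qquad
\bar\Phi=\frac{|X|^2}{9t^2},
\end{equation}
which is the Newtonian form of the Einstein--de Sitter universe. We ask
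whether \eqref{EdS} is stable as $t\to\infty$.

We assume throughout that $1<\gamma<4/3$. We choose units in which the
initial time is $t=1$ and $P_0\gamma(6\pi)^{1-\gamma}=(\frac43-\gamma)^2$.
In the variables $\tau=t^{4/3-\gamma}$ and $x=t^{-2/3}X$, put
\[
\varrho=\bar\varrho\,(1+\delta),\qquad
u=\bar u+(\tfrac43-\gamma)t^{1-\gamma}v,\qquad
\nabla_X\Phi=\nabla_X\bar\Phi+\tfrac23t^{-4/3}E .
\]
Thus $\delta$ is the density contrast and $v$ is the peculiar velocity
divided by the background sound speed. With $m=(1+\delta)v$ and
\[
\sigma=\frac{2}{4-3\gamma}\in(2,\infty),\qquad b=1+\frac\sigma2,\qquad
g=\frac32\sigma^2,
\]
System \eqref{EP} turns into
\begin{equation}\label{S}
\left\{\begin{array}{l}
\partial_\tau\delta+\dv m=0,\qquad E=\nabla\Delta^{-1}\delta,\\[2pt]
\partial_\tau m+\dfrac b\tau m+\nabla\delta+\dfrac g{\tau^2}E=-\dv F,\\[6pt]
(\delta,m)|_{\tau=1}=(\delta_0,m_0),
\end{array}\right.
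\end{equation}
where
\[
F=m\otimes v+G(\delta)\Id+\frac g{\tau^2}\Big(E\otimes E-\frac{|E|^2}2\Id\Big),
\qquad G(\delta)=\frac{(1+\delta)^\gamma-1}{\gamma}-\delta .
\]
Note that $\gamma=6/5$ corresponds to $\sigma=5$, and that
$\tau^{\sigma-5}=t^{5\gamma-6}$.

The linear theory goes back to Bonnor \cite{Bo} (see also \cite{W}). By
\eqref{S},
\begin{equation}\label{ode}
\partial_\tau^2\widehat\delta+\frac b\tau\partial_\tau\widehat\delta
+\Big(|\xi|^2-\frac g{\tau^2}\Big)\widehat\delta=-\xi\cdot\widehat F\xi .
\end{equation}
If $F$ is dropped, a typical mode with $|\xi|\leq1$ is multiplied by a
factor of size
\[
\tau^\sigma\quad\text{for }\tau|\xi|\ll1,\qquad\qquad
|\xi|^{-\sigma}(\tau|\xi|)^{-b/2}\quad\text{for }\tau|\xi|\gg1 .
\]
The first regime is the Jeans instability. On a torus, all nonzero modes
have left it after a fixed time. In $\R^3$ there are growing modes at every
time, and the total amplification $|\xi|^{-\sigma}$ is unbounded. Removing
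the long waves from the data does not remove the difficulty. As Zel'dovich
\cite{Z} and Peebles \cite{P} observed, the right side of \eqref{ode}
creates a tail $\widehat\delta\sim|\xi|^2$. Formally, this tail contributes
$\int_{\tau|\xi|\leq1}\tau^\sigma|\xi|^2d\xi\approx\tau^{\sigma-5}$ to the
density contrast.

The nonlinear theory began with Brauer, Rendall and Reula \cite{BRR}, who
proved the stability of periodic Newtonian cosmologies with a positive
cosmological constant. Decelerated expansion damps much less. Fajman, Ofner,
Oliynyk and Wyatt \cite{FOOW} proved stability for relativistic fluids on
fixed decelerating backgrounds. With Maliborski \cite{FMOOW}, they treated
the Euler--Poisson system with a linear pressure law and an expansion faster
than $t^{2/3}$. The Einstein--de Sitter rate $t^{2/3}$ was reached by
Bernhardt, Fajman and Wyatt \cite{BFW}, after numerical work of Fajman and
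Marshall \cite{FM}. They proved future stability for the Einstein--Euler
equations on $\mathbb T^3$ with polytropic index $n>3$, that is,
$1<\gamma<4/3$. In $\R^3$, Had\v zi\'c and Jang \cite{HJ} constructed global
expanding solutions of \eqref{EP} with small finite mass. As far as we know,
the nonlinear stability of \eqref{EdS} in the whole space has not been
proved for any $\gamma$. In this paper we decide the question for all
$1<\gamma<4/3$.

We call the data \emph{admissible} if $(\delta_0,v_0)\in B^{5/2}_{2,1}$,
$E_0\in L^2$ and $\inf(1+\delta_0)>0$. A solution always means the unique
strong solution of Proposition \ref{local}. For $0<r\leq5/2$ we set
\begin{gather*}
\cL(\tau)=\tau^{-3/2}\|(\delta,v,\tau^{-1}E)(\tau)\|_{L^2},\qquad
\cH_r(\tau)=\tau^{r-3/2}\|(\delta,v)(\tau)\|_{\dot B^r_{2,1}},\\
\cN_r=\cL+\cH_r,\qquad \cN=\cN_{5/2}.
\end{gather*}
Interpolation and embedding give $\cN_r\lesssim\cN$ and
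\begin{equation}\label{emb}
\|(\delta,v)\|_{L^\infty}\lesssim\cH_{3/2}\lesssim\cN,\qquad
\tau\|\nabla(\delta,v)\|_{L^\infty}\lesssim\cN .
\end{equation}
The long waves of the data are measured, for $\mu\geq0$, by
\[
\cD_\mu=\sup_{k>0}k^{-\mu}\big\||\xi|^{-1}
(\widehat\delta_0,\xi\cdot\widehat m_0)\big\|_{L^2(|\xi|\leq k)} .
\]
For $\mu>0$ this is equivalent to the norm of $(\delta_0,\dv m_0)$ in
$\dot B^{-\mu-1}_{2,\infty}$. Admissible data are called \emph{compensated}
if $\delta_0$ and $m_0$ are Schwartz functions and
\[
\int\delta_0\,dx=0,\qquad\int x\,\delta_0\,dx=0,\qquad\int m_0\,dx=0 .
\]
Such data have $\cD_{5/2}<\infty$. Our first result concerns stability.

\begin{thm}\label{T1}
Let $1<\gamma<6/5$ and $\mu\geq\max(0,\sigma-\frac52)$. Let
$0<r\leq\frac52$ and $\beta\geq0$ satisfy
\begin{equation}\label{beta}
\beta\leq\min\Big(\mu+\frac52-\sigma,\ 5-\sigma\Big),\qquad
\beta<2+\frac\sigma4-r .
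\end{equation}
There are $c,C>0$, depending on $\gamma,\mu,r,\beta$, such that admissible
data with $\cN(1)+\cD_\mu\leq c$ generate a global solution of \eqref{S},
and
\begin{equation}\label{main}
\cN(\tau)+\tau^\beta\cN_r(\tau)\leq C\big(\cN(1)+\cD_\mu\big)
\qquad\text{for all }\tau\geq1 .
\end{equation}
The condition on $\mu$ is optimal. If $0\leq\mu<\sigma-\frac52$, there are
$c_*>0$ and a sequence of compensated data with $\cN(1)+\cD_\mu\to0$ whose
solutions satisfy $\sup_\tau\|\delta(\tau)\|_{L^\infty}\geq c_*$.
\end{thm}

\begin{rem}
The choice $\beta=0$ is always allowed. If $\mu>\sigma-\frac52$, one may
take $r=\frac52$ and some $\beta>0$, so that the norms in \eqref{emb} decay
algebraically. This covers small compensated data for all $1<\gamma<6/5$.
If $\gamma\leq16/15$, one may take $\mu=0$, and then only $\cN(1)$ has to be
small.
\end{rem}

The range of $\gamma$ in Theorem \ref{T1} cannot be enlarged, even for
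compactly supported data.

\begin{thm}\label{T2}
Let $6/5\leq\gamma<4/3$. There are $m_*\in C_c^\infty(\R^3;\R^3)$ with
$\int m_*\,dx=0$ and $c_*>0$ with the following property. For every small
$\eps>0$, the solution with data $(\delta_0,m_0)=(0,\eps m_*)$ exists on an
interval $[1,T_\eps]$ and
\[
\|\delta(T_\eps)\|_{L^\infty}\geq c_* .
\]
If $\gamma>6/5$, every nonzero divergence free $m_*\in C_c^\infty$ has this
property, with $T_\eps\approx\eps^{-2/(\sigma-5)}$. If $\gamma=6/5$, the
field $m_*$ can be chosen so that $\log T_\eps\approx\eps^{-1}$.
\end{thm}

\begin{rem}
Both instabilities are nonlinear effects. For divergence free $m_*$, the
linearized solution is $\delta=0$, $m=\eps\tau^{-b}m_*$, and it decays. At
$\gamma=6/5$ the Zel'dovich tail is neutral, and the growth comes from a
Riccati equation for its quadrupole part.
\end{rem}

To describe the large time behavior, we introduce the peculiar energy
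\[
H(\tau)=\int\Big(\frac12(1+\delta)|v|^2+\frac{G(\delta)}{\gamma-1}
-\frac g{2\tau^2}|E|^2\Big)dx
\]
and, for compensated data, the number
\begin{equation}\label{E}
\cE=H(1)+\sigma\int x\cdot m_0\,dx+\frac{3\sigma^2}4\int|x|^2\delta_0\,dx .
\end{equation}
Up to a constant factor, $\cE$ is the total energy that the perturbation
adds to \eqref{EdS}. We also put
$\Psi(y)=c_\sigma(1-|y|^2)_+^{(5\sigma-6)/4}$, with $c_\sigma$ such that
$\int\Psi\,dy=1$.

\begin{thm}\label{T3}
Let $1<\gamma<4/3$. Consider a global solution with compensated data, of any
size, such that $\delta$ is bounded and
\begin{equation}\label{int}
\int_1^\infty\tau^{4-\sigma}\cL^2(\tau)\,d\tau<\infty .
\end{equation}
Then there is a symmetric matrix $Q_\infty$ with $\sigma\tr Q_\infty=\cE$
such that
\[
\tau^{5-\sigma}\delta(\tau,\tau\,\cdot)\longrightarrow
\frac2{5\sigma}\,Q_\infty:\nabla^2\Psi\qquad\text{as }\tau\to\infty,
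\]
in the sense that the Fourier transforms converge locally uniformly.
\end{thm}

In the stable range, this gives upper and lower bounds in the original
variables.

\begin{cor}\label{C1}
Let $1<\gamma<6/5$, $0<a\leq6-5\gamma$ and $a<(5-3\gamma)/6$. For
compensated data with $\cN(1)+\cD_{5/2}$ small enough, Theorem \ref{T3}
applies, and for large $t$
\[
|\cE|\,t^{5\gamma-6}\lesssim
\Big\|\frac{\varrho(t)}{\bar\varrho(t)}-1\Big\|_{L^\infty}
\lesssim\big(\cN(1)+\cD_{5/2}\big)\,t^{-a}.
\]
In particular, the exact rate is $t^{5\gamma-6}$ if $31/27<\gamma<6/5$ and
$\cE\neq0$.
\end{cor}

In the unstable range, it gives an obstruction that needs no smallness.

\begin{cor}\label{C2}
Let $6/5\leq\gamma<4/3$. No global solution with compensated data, bounded
$\delta$ and $\cE\neq0$ satisfies \eqref{int}.
\end{cor}

\begin{rem}
The exponent $6/5$ has a simple meaning. An excess of energy drives a blast
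wave of radius $t^{4/5}$ through an Einstein--de Sitter universe \cite{Be},
while sound travels a distance $t^{2-\gamma}$. Stability holds exactly when
sound is faster. We do not treat the isothermal case $\gamma=1$ or the
Einstein--Euler equations, and we make no claim about the solution after the
time $T_\eps$.
\end{rem}

Theorems \ref{T1} and \ref{T2} are deduced from one time-weighted
inequality, Proposition \ref{key}, which holds for all $\sigma>2$ and allows
growing as well as decaying weights. Its proof has three steps. In the first
step we treat the region $\tau|\xi|\leq R$. A frequency in this region has
been there at all earlier times, so \eqref{ode} can be integrated with only
an $L^1$ bound on $F$. It matters here that the gravitational nonlinearity,
like the other ones, enters \eqref{ode} with two derivatives. At low
frequencies the density is measured with one derivative less than the
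momentum, in a negative Besov norm. This device was used for the
Navier--Stokes--Poisson system by Chikami and Danchin \cite{CD} and, with a
free index, by Shi and Xu \cite{SX}.

In the second step we estimate the dyadic blocks of the system in the
symmetric variables of Makino \cite{M}. A cross term shares the friction
equally between density and velocity. Such a corrected energy appears in
\cite{FOOW}; see also \cite{CPSZ} for the Euler equations with time
dependent damping in critical spaces. The third step combines the two
bounds. The instability proofs use a bootstrap up to an escape time, in the
manner of Guo and Strauss \cite{GS}. Unlike in that setting, the growth is
absent from the linear approximation.

Section 2 collects the analytic tools, a representation formula and the
energy identity. Section 3 contains the proofs of the results above.

\section{Preliminary}
We write $A\lesssim B$ if $A\leq CB$, and $A\approx B$ if also
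$B\lesssim A$. Constants may depend on $\gamma,\mu,r,\beta$, but never on
time. The Fourier transform is $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$.
We put $\mathbb Q=\nabla\Delta^{-1}\dv$ and $\mathbb P=\Id-\mathbb Q$.

Let $\ddj$ be the homogeneous Littlewood--Paley blocks, with symbols
supported in $\frac342^j\leq|\xi|\leq\frac832^j$. Then
$\|f\|_{\dot B^r_{2,1}}=\sum_{j\in\mathbb Z}2^{jr}\|\ddj f\|_{L^2}$, and
$B^r_{2,1}=L^2\cap\dot B^r_{2,1}$ for $r>0$. The following product,
commutator and composition estimates are proved in \cite[Chap.~2]{BCD}.

\begin{prop}\label{besov}
Let $0<r\leq5/2$ and $f,h\in B^{5/2}_{2,1}(\R^3)$. Then
\begin{gather*}
\|f\nabla h\|_{\dot B^{r-1}_{2,1}}\lesssim
\|f\|_{\dot B^{3/2}_{2,1}}\|h\|_{\dot B^r_{2,1}},\\
\sum_j2^{jr}\|[f,\ddj]\nabla h\|_{L^2}\lesssim
\|f\|_{\dot B^{5/2}_{2,1}}\|h\|_{\dot B^r_{2,1}} .
\end{gather*}
If $f$ takes its values in a compact interval $I$, and $\Theta$ is smooth
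near $I$ with $\Theta(0)=0$, then
$\|\Theta(f)\|_{\dot B^r_{2,1}}\leq C(\Theta,I,r)\|f\|_{\dot B^r_{2,1}}$.
\end{prop}

Let $\bar\gamma=(\gamma-1)/2$ and
$n=((1+\delta)^{\bar\gamma}-1)/\bar\gamma$. Then \eqref{S} is equivalent to
\begin{equation}\label{sym}
\left\{\begin{array}{l}
\partial_\tau n+\dv v=f_1,\\[2pt]
\partial_\tau v+\nabla n+\dfrac b\tau v+\dfrac g{\tau^2}E=f_2,\\[6pt]
\partial_\tau E=-\mathbb Qm,
\end{array}\right.
\qquad
\begin{array}{l}
f_1=-v\cdot\nabla n-\bar\gamma\,n\dv v,\\[2pt]
f_2=-v\cdot\nabla v-\bar\gamma\,n\nabla n .
\end{array}
\end{equation}
The constraint $E=\nabla\Delta^{-1}\delta$ is propagated by \eqref{sym}.
This is a symmetric hyperbolic system with additional terms of order zero.
Away from vacuum, these terms are Lipschitz on bounded sets of
$B^{5/2}_{2,1}$, for the norms of both $B^{5/2}_{2,1}$ and $L^2$. The
standard local theory \cite[Chap.~4]{BCD} therefore gives the following.

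\begin{prop}\label{local}
Admissible data generate a unique maximal solution with $1+\delta>0$ and
\[
(\delta,v,E)\in C([1,T^*);B^{5/2}_{2,1})\cap C^1([1,T^*);B^{3/2}_{2,1}).
\]
If $\cN$ is bounded and $\|\delta\|_{L^\infty}\leq1/2$ on $[1,T^*)$, then
$T^*=\infty$.
\end{prop}

Whenever $\delta$ is bounded, we have $|G(\delta)|\lesssim\delta^2$, and so
\begin{equation}\label{F1}
\|F(\tau)\|_{L^1}+|H(\tau)|\lesssim\tau^3\cL^2(\tau).
\end{equation}

We next study the propagator of \eqref{ode}. Let $\nu=5\sigma/4$, and let
$\psi(z)$ be the multiple of $z^{-\nu}J_\nu(z)$ with $\psi(0)=1$. By the
classical properties of Bessel functions, $\widehat\Psi(\zeta)=\psi(|\zeta|)$
and
\begin{equation}\label{bessel}
|\psi(z)|+|\psi'(z)|\lesssim(1+z)^{-\nu-1/2}.
\end{equation}
Since $\Psi$ is an even probability density on the unit ball, we also have
$\psi\geq\cos1>0$ on $[0,1]$. We put
\[
\Gamma(z)=\binom{\Gamma_1(z)}{\Gamma_2(z)}
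=\frac2{5\sigma}\binom{\psi(z)}{\sigma\psi(z)+z\psi'(z)},\qquad
\mathbf e=\binom01 .
\]

\begin{lem}\label{prop}
There is a continuous matrix function $K$ on $[0,\infty)\times[0,1]$ with
the following property. If $k\geq0$ and
$y''+b\tau^{-1}y'+(k^2-g\tau^{-2})y=0$, then $Y=(y,\tau y')^T$ satisfies
\[
Y(\tau)=(\tau/s)^\sigma K(k\tau,s/\tau)Y(s)\qquad\text{for }0<s\leq\tau .
\]
Moreover, $K(z,0)(y_0,y_1)^T=(\frac{3\sigma}2y_0+y_1)\Gamma(z)$.
\end{lem}

\begin{proof}
We have $\tau Y'=(M_0-k^2\tau^2M_1)Y$ with
\[
M_0=\begin{pmatrix}0&1\\g&1-b\end{pmatrix},\qquad
M_1=\begin{pmatrix}0&0\\1&0\end{pmatrix}.
\]
By scaling, the propagator depends only on $z=k\tau$ and $\theta=s/\tau$.
This defines $K(z,\theta)$ for $\theta>0$. The eigenvalues of $M_0$ are
$\sigma$ and $-3\sigma/2$, and the projector for the first one is
\[
\Pi(y_0,y_1)^T=\tfrac2{5\sigma}\big(\tfrac{3\sigma}2y_0+y_1\big)(1,\sigma)^T.
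\]
With $K_0(\theta)=\Pi+\theta^{5\sigma/2}(\Id-\Pi)$, Duhamel's formula reads
\[
K(z,\theta)=K_0(\theta)-z^2\int_\theta^1K_0(w)M_1K(wz,\theta/w)\,w\,dw .
\]
Hence $K=\sum_{l\geq0}z^{2l}K_l(\theta)$, where
$K_{l+1}(\theta)=-\int_\theta^1K_0(w)M_1K_l(\theta/w)w^{2l+1}dw$. By
induction and dominated convergence, each $K_l$ is continuous on $[0,1]$
and $|K_l|\leq C^{l+1}/l!$. So $K$ is continuous up to $\theta=0$, and
$K(0,0)=\Pi$.

Letting $s\to0$, we see that $z^\sigma K(z,0)$ solves the system with
$k=1$. The solutions of the scalar equation with $k=1$ are $z^{-\sigma/4}$
times Bessel functions of order $\nu$. Those that are $O(z^\sigma)$ at the
origin are the multiples of $z^\sigma\psi(z)$. This identifies $K(z,0)$.
\end{proof}

For a solution of \eqref{S}, define
\begin{gather*}
Y(\tau,\xi)=(\widehat\delta,\tau\partial_\tau\widehat\delta\,)^T
=(\widehat\delta,-i\tau\xi\cdot\widehat m)^T,\qquad
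\cY(\tau,\zeta)=\tau^{-3}Y(\tau,\zeta/\tau),\\
U(\tau,y)=(\delta,m,\tau^{-1}E)(\tau,\tau y),\qquad
U^\perp(\tau,y)=(0,\mathbb Pm,0)(\tau,\tau y).
\end{gather*}
If $\|\delta\|_{L^\infty}\leq1/2$, then $\|U\|_{L^2}\approx\cL$. The first
component $\cY_1$ is the Fourier transform of $\delta(\tau,\tau\,\cdot)$,
and
\begin{equation}\label{UY}
\widehat U=\Xi(\zeta)\cY+\widehat{U^\perp},\qquad
\Xi(\zeta)\binom{y_0}{y_1}
=\Big(y_0,\ \frac{i\zeta}{|\zeta|^2}y_1,\ -\frac{i\zeta}{|\zeta|^2}y_0\Big).
\end{equation}
Equation \eqref{ode} and Lemma \ref{prop} give the representation formula
\begin{equation}\label{rep}
\begin{split}
\tau^{5-\sigma}\cY(\tau,\zeta)={}&K(|\zeta|,1/\tau)\,\tau^2Y(1,\zeta/\tau)\\
&-\int_1^\tau s^{1-\sigma}\big(\zeta\cdot\widehat F(s,\zeta/\tau)\zeta\big)
K(|\zeta|,s/\tau)\,\mathbf e\,ds .
\end{split}
\end{equation}

For compensated data we introduce the symmetric matrices
\begin{gather*}
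Q_0=\frac12\int(x\otimes m_0+m_0\otimes x)\,dx
+\frac{3\sigma}4\int x\otimes x\,\delta_0\,dx,\\
Q(\tau)=Q_0+\int_1^\tau s^{1-\sigma}\widehat F(s,0)\,ds .
\end{gather*}
A Taylor expansion of $Y(1,\cdot)$ at the origin and Lemma \ref{prop} show
that
\begin{equation}\label{data}
K(|\zeta|,1/\tau)\,\tau^2Y(1,\zeta/\tau)
=-(\zeta\cdot Q_0\zeta)\Gamma(|\zeta|)+o(1)|\zeta|^2
\end{equation}
as $\tau\to\infty$, locally uniformly in $\zeta$. The trace of $Q$ is
determined by the next identity. It is a form of the cosmic energy equation
of Layzer and Irvine and of Dmitriev and Zel'dovich (see \cite{DZ,L,P}).

\begin{lem}\label{energy}
For compensated data, $\sigma\tr Q(\tau)+\tau^{2-\sigma}H(\tau)=\cE$ on
$[1,T^*)$.
\end{lem}

\begin{proof}
Let $H_1,H_2,H_3$ be the kinetic, internal and gravitational parts of $H$.
From \eqref{S} and $\partial_\tau E=-\mathbb Qm$ we get
\begin{gather*}
H_1'=-\frac{2b}\tau H_1-\int m\cdot\frac{\nabla G'(\delta)}{\gamma-1}\,dx
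-\frac g{\tau^2}\int m\cdot E\,dx,\\
H_2'=\int m\cdot\frac{\nabla G'(\delta)}{\gamma-1}\,dx,\qquad
H_3'=-\frac2\tau H_3+\frac g{\tau^2}\int m\cdot E\,dx .
\end{gather*}
Since $2b=\sigma+2$ and $\sigma-2=3(\gamma-1)\sigma$, it follows that
\[
(\tau^{2-\sigma}H)'=-\sigma\tau^{1-\sigma}\big(2H_1+3(\gamma-1)H_2+H_3\big)
=-\sigma\tau^{1-\sigma}\int\tr F\,dx .
\]
The right side is $-\sigma\tr Q'$. At $\tau=1$ the identity is \eqref{E}.
\end{proof}

For lower bounds, we fix a nonzero radial function $\chi$ with
$0\leq\widehat\chi\in C_c^\infty(\{0<|\zeta|<1\})$.

\begin{lem}\label{detect}
For every real symmetric matrix $Q$, $2\leq p\leq\infty$ and
$f\in L^2\cap L^p$,
\[
|Q|\lesssim\|f\|_{L^p}+\big\|\widehat f(\zeta)
+(\zeta\cdot Q\zeta)\Gamma_1(|\zeta|)\big\|_{L^2(|\zeta|\leq1)} .
\]
\end{lem}

\begin{proof}
Since $\Gamma_1>0$ on $[0,1]$, we have
$|Q|^2\approx\int(\zeta\cdot Q\zeta)^2\Gamma_1\widehat\chi\,d\zeta$. In this
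integral, add $\widehat f$ to the factor $(\zeta\cdot Q\zeta)\Gamma_1$ and
subtract it again. The claim follows from the Cauchy--Schwarz inequality and
from
\[
\Big|\int\widehat f\,(\zeta\cdot Q\zeta)\widehat\chi\,d\zeta\Big|
\lesssim|Q|\,\|f\|_{L^p}\|\nabla^2\chi\|_{L^{p'}} .\qedhere
\]
\end{proof}

\section{The proof of stability and instability}
The first three subsections prove the following time-weighted inequality.

\begin{prop}\label{key}
Let $1<\gamma<4/3$, $\mu\geq0$, $0<r\leq\frac52$ and
$0\leq\beta<\eta:=2+\frac\sigma4-r$. There are $c_0>0$ and $C_0\geq1$,
depending only on these numbers, with the following property. Suppose that a
solution satisfies $\cN\leq c_0$ on $[1,T]$. Let $\omega>0$ be continuous,
with $\tau^\beta\omega(\tau)$ nondecreasing, and assume that on $[1,T]$
\begin{equation}\label{omega}
\cN(1)\tau^{-\beta}+\cD_\mu\tau^{\sigma-\frac52-\mu}
+\tau^{\sigma-5}\int_1^\tau s^{4-\sigma}\cL^2(s)\,ds\leq\omega(\tau).
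\end{equation}
Then $\cN_r\leq C_0\,\omega$ on $[1,T]$.
\end{prop}

By \eqref{emb}, we may take $c_0$ so small that
$\|\delta\|_{L^\infty}\leq1/2$. Note that $(r,\beta)=(\frac52,0)$ is
allowed, because $\sigma>2$.

\subsection{First Step: Control of the Long Waves}
Let $R\geq1$. Constants that depend on $R$ carry it as a subscript. For
$|\zeta|\leq R$ we have $|K(|\zeta|,\cdot)|\leq C_R$ and
$|\Xi(\zeta)|\leq C_R|\zeta|^{-1}$. A change of variables gives
\[
\tau^{\sigma-3}\big\||\zeta|^{-1}Y(1,\zeta/\tau)\big\|_{L^2(|\zeta|\leq R)}
\lesssim R^\mu\cD_\mu\tau^{\sigma-\frac52-\mu}.
\]
Hence \eqref{rep}, \eqref{F1} and \eqref{omega} imply that
$\|\Xi\cY\|_{L^2(|\zeta|\leq R)}\leq C_R\,\omega$.

The solenoidal part satisfies
$\partial_\tau(\tau^b\mathbb Pm)=-\tau^b\mathbb P\dv F$. Using \eqref{F1}
again, we find
\begin{equation}\label{sol}
\|\widehat{U^\perp}\|_{L^2(|\zeta|\leq R)}\leq C\cN(1)\tau^{-b-\frac32}
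+C_R\int_1^\tau\Big(\frac s\tau\Big)^{b+4}\cL^2(s)\,\frac{ds}s .
\end{equation}
This is at most $C_R\,\omega$, since $b+\frac32>\beta$ and $b+4>5-\sigma$.

For $\tau|\xi|>R$ we have $\tau^{-1}|\widehat E|\leq|\widehat\delta|$.
Writing $m=v+\delta v$, we get
\begin{equation}\label{tail}
\|\widehat U\|_{L^2(|\zeta|>R)}\leq CR^{-r}\cH_r+C\cN\cL .
\end{equation}
We add the three bounds and absorb $C\cN\cL$ by taking $c_0$ small. In view
of \eqref{UY}, this yields
\begin{equation}\label{low}
\cL\leq C_R\,\omega+CR^{-r}\cH_r\qquad\text{on }[1,T],
\end{equation}
with $C$ independent of $R$.

\subsection{Second Step: Energy Estimates for the Short Waves}
In this step $\|\cdot\|$ is the $L^2$ norm. Let $W=(n,v)$, $W_j=\ddj W$ and
$E_j=\ddj E$. By Proposition \ref{besov}, the norms of $n$ and $\delta$ are
equivalent in $L^2$ and in the Besov spaces used below. Put
\[
Z_j=\|\nabla W\|_{L^\infty}\|W_j\|+\sum_{k,l}\|[W^k,\ddj]\nabla W^l\|
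+(2^j\tau)^{-1}\|\ddj(f_1,f_2)\|,
\]
where $W^k$ are the components of $W$. Proposition \ref{besov} and
\eqref{emb} give
\begin{equation}\label{Z}
\tau^{r-3/2}\sum_j2^{jr}Z_j\lesssim\tau^{-1}\cN\cH_r .
\end{equation}

We apply $\ddj$ to the first two equations of \eqref{sym} and take the
scalar product with $W_j$. Up to commutators, the nonlinear terms contribute
\[
\frac12\int\dv v\,|W_j|^2dx+\bar\gamma\int n_j\,v_j\cdot\nabla n\,dx .
\]
Therefore, with $\|W_j\|^2=\|n_j\|^2+\|v_j\|^2$,
\begin{equation}\label{en1}
\frac d{d\tau}\|W_j\|^2+\frac{2b}\tau\|v_j\|^2
\leq C\big(Z_j+\tau^{-2}\|E_j\|\big)\|W_j\| .
\end{equation}
The cross term $I_j=\int v_j\cdot\nabla(-\Delta)^{-1}n_j\,dx$ satisfies
$|I_j|\leq2^{-j}\|W_j\|^2$ and
\begin{equation}\label{en2}
I_j'+\frac b\tau I_j\leq\|\mathbb Qv_j\|^2-\|n_j\|^2
+C2^{-j}\big(\|\ddj(f_1,f_2)\|+\tau^{-2}\|E_j\|\big)\|W_j\| .
\end{equation}
We define
\[
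h_j=\frac b{\tau+2^{1-j}b},\qquad L_j^2=\|W_j\|^2+h_jI_j,\qquad
d_j=\min\big(1,(2^j\tau)^{-1}\big).
\]
Since $2^{-j}h_j\leq\frac12$, we have $L_j\approx\|W_j\|$ for all $j$ and
$\tau$. Moreover,
\[
0\leq\frac b\tau-h_j\lesssim\frac{d_j}\tau,\qquad 2^{-j}h_j\lesssim d_j,
\qquad|h_j'|\leq\frac{h_j}\tau .
\]
Add $h_j$ times \eqref{en2} to \eqref{en1}. The leading terms satisfy
\[
-\frac{2b}\tau\|v_j\|^2+h_j\big(\|\mathbb Qv_j\|^2-\|n_j\|^2\big)
\leq-\frac b\tau\|W_j\|^2+C\frac{d_j}\tau\|W_j\|^2,
\]
and both $h_j'I_j$ and $\tau^{-1}h_jI_j$ are $O(\tau^{-1}d_j\|W_j\|^2)$.
Thus
\begin{equation}\label{en3}
(L_j^2)'+\frac b\tau L_j^2\leq\frac C\tau
\big(d_j\|W_j\|+\tau^{-1}\|E_j\|+\tau Z_j\big)L_j .
\end{equation}

Let $A\geq1$. For $2^j\tau\leq A$ we bound the blocks by the $L^2$ norms and
sum a geometric series. For $2^j\tau>A$ we use $d_j\leq A^{-1}$ and
$\tau^{-1}\|E_j\|\lesssim A^{-1}\|\ddj\delta\|$. This gives
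\begin{equation}\label{split}
\tau^{r-3/2}\sum_j2^{jr}\big(d_j\|W_j\|+\tau^{-1}\|E_j\|\big)
\lesssim A^r\cL+A^{-1}\cH_r .
\end{equation}
Now integrate \eqref{en3} as an inequality for $\tau^{b/2}L_j$, multiply by
$2^{jr}$ and sum over $j$. Since $\eta=\frac b2+\frac32-r$, estimates
\eqref{Z} and \eqref{split} lead to
\begin{equation}\label{high}
\cH_r(\tau)\lesssim\cN(1)\tau^{-\eta}+\int_1^\tau\Big(\frac s\tau\Big)^\eta
\big(A^r\cL+(A^{-1}+c_0)\cH_r\big)(s)\,\frac{ds}s ,
\end{equation}
with a constant independent of $A$.

\subsection{Third Step: Closing the Time-Weighted Inequality}
Let $\cL^*$ and $\cH^*$ be the suprema of $\cL/\omega$ and $\cH_r/\omega$ on
$[1,T]$. For $s\leq\tau$ we have $\omega(s)\leq(\tau/s)^\beta\omega(\tau)$.
As $\beta<\eta$, inequality \eqref{high} gives
\[
\cH^*\lesssim1+A^r\cL^*+(A^{-1}+c_0)\cH^* .
\]
We fix $A$ large and $c_0$ small, and obtain $\cH^*\leq C(1+\cL^*)$. This
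constant does not depend on $R$. By \eqref{low},
$\cL^*\leq C_R+CR^{-r}(1+\cL^*)$. Fixing $R$ large, we conclude that
$\cL^*+\cH^*\leq C_0$. Proposition \ref{key} is proved.\qed

\subsection{The proof of Theorem \ref{T1}}
Let $2<\sigma<5$ and $\eps=\cN(1)+\cD_\mu$. We may assume that $\eps>0$.
Suppose that $\cN\leq M\leq c_0$ on $[1,T]$. Proposition \ref{key}, with
$(r,\beta)=(\frac52,0)$ and a constant $\omega$, gives
\[
\cN\leq C_0\Big(\eps+\frac{M^2}{5-\sigma}\Big)\qquad\text{on }[1,T].
\]
If $\eps$ is small, a continuity argument and Proposition \ref{local} show
that the solution is global and that $\cN\leq2C_0\eps$.

Next, let $(r,\beta)$ satisfy \eqref{beta}. Then
\[
\tau^{\sigma-5}\int_1^\tau s^{4-\sigma-2\beta}ds\lesssim\tau^{-\beta}.
\]
Indeed, if $\beta<5-\sigma$ we use $s^{-2\beta}\leq s^{-\beta}$, and if
$\beta=5-\sigma$ the integral is bounded. Put
$M(T)=\sup_{[1,T]}\tau^\beta\cN_r$. Then \eqref{omega} holds with
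$\omega=C(\eps+M(T)^2)\tau^{-\beta}$, and so $M(T)\lesssim\eps+M(T)^2$.
Since $M$ is continuous and $M(1)\lesssim\eps$, we get \eqref{main}.

It remains to prove the optimality. Let
$0\leq\mu<\mu_c:=\sigma-\frac52$. For small $\kappa>0$ and large $T$, take
the compensated data
\[
\delta_0(x)=\kappa T^{-\sigma}\chi(x/T),\qquad m_0=0 .
\]
They satisfy $\cN(1)+\cD_\mu\lesssim\kappa T^{\mu-\mu_c}$ and
$\cD_{\mu_c}\lesssim\kappa$. By the first part, applied with $\mu_c$, the
solution is global and $\cN\lesssim\kappa$. By \eqref{rep} and \eqref{F1},
\[
\cY_1(T,\zeta)=\kappa K_{11}(|\zeta|,1/T)\widehat\chi(\zeta)+O(\kappa^2)
\qquad\text{for }|\zeta|\leq1 .
\]
As $T\to\infty$, $K_{11}(\cdot,1/T)$ tends uniformly on $[0,1]$ to
$\frac35\psi>0$. Integration against $\widehat\chi$ gives
$\|\delta(T)\|_{L^\infty}\geq c\kappa-C\kappa^2$ for large $T$. We fix
$\kappa$ small and let $T\to\infty$.\qed

\subsection{The proof of Theorem \ref{T2} for $\gamma>6/5$}
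Let $\lambda=\sigma-5>0$, and let $m_*\in C_c^\infty$ be nonzero and
divergence free. Constants may now depend on $m_*$. We have $Y(1,\cdot)=0$,
$\cD_0=0$ and $\cN(1)=N_*\eps$ with $N_*>0$. For a small $\kappa>0$, define
$T_\eps$ by $\eps^2T_\eps^\lambda=\kappa$.

Let $c_0,C_0$ correspond to $(\mu,r,\beta)=(0,\frac52,0)$, and put
$A=2C_0N_*$ and $B=8C_0A^2/\lambda$. We assume that $\kappa\leq A^2/B^2$ and
$A\eps+B\kappa\leq c_0$. We claim that the solution exists on $[1,T_\eps]$
and satisfies
\begin{equation}\label{boot1}
\cN(\tau)\leq A\eps+B\eps^2\tau^\lambda .
\end{equation}
If \eqref{boot1} holds on $[1,T]$ with $T\leq T_\eps$, then \eqref{omega}
holds with
\[
\omega=N_*\eps+\frac2\lambda(A^2+B^2\kappa)\eps^2\tau^\lambda
\leq\frac1{2C_0}\big(A\eps+B\eps^2\tau^\lambda\big).
\]
So Proposition \ref{key} improves \eqref{boot1} by a factor $2$, and the
claim follows by continuity.

Fix $S>1$ and put $\widetilde m=m-\eps\tau^{-b}m_*$. The triple
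$(\delta,\widetilde m,E)$ solves the linear part of \eqref{S} with zero data
and source $-\dv F$, and $\partial_\tau E=-\mathbb Q\widetilde m$. By
\eqref{boot1},
\[
\|\dv F\|_{L^2}=\big\|\dv(m\otimes v)+\nabla G(\delta)
+g\tau^{-2}\delta E\big\|_{L^2}\leq C_S\eps^2\qquad\text{on }[1,S].
\]
The $L^2$ energy estimate gives
$\|(\delta,\widetilde m,E)\|_{L^2}\leq C_S\eps^2$ on $[1,S]$. Therefore
\begin{equation}\label{lim}
\eps^{-2}F(s)\to s^{-2b}m_*\otimes m_*\quad\text{in }L^1
\text{ as }\eps\to0,\quad\text{uniformly for }1\leq s\leq S .
\end{equation}

At $\tau=T_\eps$, formula \eqref{rep} reads
\[
\cY_1(T_\eps,\zeta)=-\kappa\int_1^{T_\eps}s^{1-\sigma}
\big(\zeta\cdot\eps^{-2}\widehat F(s,\zeta/T_\eps)\zeta\big)
K_{12}(|\zeta|,s/T_\eps)\,ds .
\]
Let $|\zeta|\leq1$. By \eqref{F1} and \eqref{boot1}, the range $s\geq S$
contributes at most
\[
C\kappa\int_S^{T_\eps}s^{-1-\lambda}(1+\eps^2s^{2\lambda})\,ds
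\lesssim\kappa(S^{-\lambda}+\kappa).
\]
On $[1,S]$ we pass to the limit by \eqref{lim} and Lemma \ref{prop}. Then we
let $S\to\infty$. As $1-\sigma-2b=-1-2\sigma$, we obtain
\[
\limsup_{\eps\to0}\sup_{|\zeta|\leq1}\big|\cY_1(T_\eps,\zeta)
+\kappa(\zeta\cdot Q_*\zeta)\Gamma_1(|\zeta|)\big|\lesssim\kappa^2,
\qquad Q_*=\frac1{2\sigma}\int m_*\otimes m_*\,dx .
\]
Lemma \ref{detect} now gives
$\liminf_{\eps\to0}\|\delta(T_\eps)\|_{L^\infty}\geq c\kappa|Q_*|-C\kappa^2$.
Since $Q_*\neq0$, this is positive for small $\kappa$.\qed

\subsection{The proof of Theorem \ref{T2} for $\gamma=6/5$}
Now $\sigma=5$, $b=7/2$ and $\nu=25/4$. Let $D=\mathrm{diag}(2,-1,-1)$. Take
\[
m_*(x)=\phi(x)Dx,\qquad\phi\in C_c^\infty\text{ radial},\qquad
\int x_1^2\phi\,dx=1 .
\]
The data $(0,\eps m_*)$ are compensated, with $Q_0=\eps D$ and
$\cN(1)+\cD_{5/2}\lesssim\eps$. By uniqueness, the solution is invariant
under the rotations about the first axis. Hence
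$Q(\tau)=\alpha(\tau)D+\frac13\tr Q(\tau)\,\Id$, where $\alpha=\frac16D:Q$
and $\alpha(1)=\eps$. Since $\tr Q_0=0$, we have $\cE=H(1)=O(\eps^2)$. As
long as $\cN\leq c_0$, Lemma \ref{energy} and \eqref{F1} give
\begin{equation}\label{trace}
|Q-\alpha D|\lesssim\eps^2+\cL^2 .
\end{equation}
Write $U=(U_1,U_2,U_3)$ for the density, momentum and field components of
$U$. As $\tr D=0$, the definition of $Q$ yields
\begin{equation}\label{alpha}
\tau\alpha'=\frac16\int\Big(\frac{U_2\cdot DU_2}{1+U_1}
+g\,U_3\cdot DU_3\Big)dy .
\end{equation}

\emph{The profile.} Define the real function $V=(V_1,V_2,V_3)$ and the error
$\cR$ by
\[
\widehat V(\zeta)=-(\zeta\cdot D\zeta)\,\Xi(\zeta)\Gamma(|\zeta|),\qquad
\cR(\tau)=\|U(\tau)-\alpha(\tau)V\|_{L^2}.
\]
By \eqref{bessel},
\begin{equation}\label{V}
|\zeta|^2\,|\Xi(\zeta)\Gamma(|\zeta|)|\lesssim(1+|\zeta|)^{-19/4},
\end{equation}
so that $V\in L^2$. By Plancherel's theorem,
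\begin{align*}
c_1&:=\frac16\int(V_2\cdot DV_2+g\,V_3\cdot DV_3)\,dy\\
&=\frac1{6(2\pi)^3}\int\frac{(3\zeta_1^2-|\zeta|^2)^3}{|\zeta|^4}
\big(\Gamma_2^2+g\Gamma_1^2\big)(|\zeta|)\,d\zeta .
\end{align*}
Since $\int_{-1}^1(3w^2-1)^3dw=\frac{32}{35}$, we have $c_1>0$.

\emph{The bootstrap.} We shall choose, in this order, a small
$\vartheta\leq\min(1,c_0)$, a large $R$, a large $S$ and a small $\kappa$.
Then we take $\eps\leq\kappa/4$ with $\eps\log S$ small. Constants without a
subscript $R$ or $S$ do not depend on these parameters. We use Proposition
\ref{key} with $(\mu,r,\beta)=(\frac52,\frac52,0)$.

With a constant $\omega$, that proposition and a continuity argument show
that the solution exists on $[1,S]$, and that there
\begin{equation}\label{start}
\cN+\cR\lesssim\eps,\qquad|\alpha-\eps|\leq C\eps^2\log S\leq\eps/2 .
\end{equation}
Let $T\geq S$, and assume that
\begin{equation}\label{boot2}
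\cR\leq\vartheta\alpha,\qquad\cN\leq\vartheta,\qquad\alpha\leq\kappa
\qquad\text{on }(S,T].
\end{equation}
This assumption is empty if $T=S$. On $(S,T]$ we have $\cL\lesssim\alpha$,
and \eqref{alpha} gives $|\tau\alpha'-c_1\alpha^2|\lesssim\vartheta\alpha^2$.
For small $\vartheta$ it follows that
\begin{equation}\label{ric}
\tfrac12c_1\alpha^2\leq\tau\alpha'\leq2c_1\alpha^2\qquad\text{on }(S,T].
\end{equation}
In particular, $\alpha$ is nondecreasing on $[S,T]$, and
$\int_S^\tau\alpha^2\,ds/s\leq2\alpha(\tau)/c_1$. Together with
\eqref{start}, this shows that \eqref{omega} holds with
$\omega(\tau)=C\alpha(\max(\tau,S))$. Proposition \ref{key} now gives, for
$S\leq\tau\leq T$,
\begin{equation}\label{ap}
\begin{gathered}
\eps+\sup_{[1,\tau]}(\cN+\alpha)+\int_1^\tau(\cN^2+\alpha^2)\frac{ds}s
\lesssim\alpha(\tau),\\
\int_1^\tau\cR^2\,\frac{ds}s\lesssim\vartheta^2\alpha(\tau)+\eps^2\log S .
\end{gathered}
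\end{equation}

\emph{The error.} Fix $\tau\in[S,T]$ and write $\alpha=\alpha(\tau)$. Below,
$o(1)$ denotes a quantity that depends only on $R$ and $S$, and tends to $0$
as $S\to\infty$ for fixed $R$. By \eqref{tail} and \eqref{V}, the region
$|\zeta|>R$ contributes at most $CR^{-5/2}\alpha+C\alpha^2$ to $\cR(\tau)$.
In the region $|\zeta|\leq R$, the solenoidal part contributes at most
$o(1)\alpha+C_R\alpha^2$, by \eqref{sol}. By \eqref{trace} and \eqref{V},
replacing $\alpha D$ with $Q(\tau)$ costs $C\alpha^2$. In view of
\eqref{UY}, it remains to estimate
\[
\big\|\Xi(\zeta)\big(\cY(\tau,\zeta)
+(\zeta\cdot Q(\tau)\zeta)\Gamma(|\zeta|)\big)\big\|_{L^2(|\zeta|\leq R)} .
\]

We insert \eqref{rep} and the definition of $Q(\tau)$. By \eqref{data}, the
terms with the data contribute $o(1)\eps$. With
$\widetilde F(s,y)=F(s,sy)$, the other terms are, up to the sign,
\[
\int_1^\tau\Xi(\zeta)\Big[\big(\zeta\cdot\widehat{\widetilde F}(s,s\zeta/\tau)
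\zeta\big)K(|\zeta|,s/\tau)\mathbf e
-\big(\zeta\cdot\widehat{\widetilde F}(s,0)\zeta\big)\Gamma(|\zeta|)\Big]
\frac{ds}s .
\]
Recall that $\|\widetilde F\|_{L^1}\lesssim\cN^2$. The range
$\tau/S\leq s\leq\tau$ therefore contributes at most $C_R\alpha^2\log S$. For
$s\leq\tau/S$ we replace $K(|\zeta|,s/\tau)\mathbf e$ with
$\Gamma(|\zeta|)$. By Lemma \ref{prop} and \eqref{ap}, this costs
$o(1)\alpha$. Next,
\[
|\widetilde F(s)|\lesssim|U(s)|^2\leq2\alpha(s)^2|V|^2+2|U(s)-\alpha(s)V|^2 .
\]
For $s\leq\tau/S$ and $|\zeta|\leq R$, it follows that
\begin{align*}
\big|\widehat{\widetilde F}(s,s\zeta/\tau)-\widehat{\widetilde F}(s,0)\big|
&\leq\int\min(2,R|y|/S)\,|\widetilde F(s,y)|\,dy\\
&\leq o(1)\alpha(s)^2+C\cR(s)^2 .
\end{align*}
This difference is multiplied by $|\zeta|^2|\Xi\Gamma|$, whose $L^2$ norm is
bounded independently of $R$ by \eqref{V}. We integrate in $s$ by means of
\eqref{ap} and collect all terms. Since $\eps\lesssim\alpha\leq\kappa$, the
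result is
\begin{equation}\label{R}
\cR(\tau)\leq\big(C\vartheta^2+CR^{-5/2}+o(1)+C_{R,S}\,\kappa\big)\alpha(\tau)
\qquad\text{on }[S,T].
\end{equation}

\emph{Conclusion.} We choose $\vartheta$, $R$, $S$ and $\kappa$ in turn so
that each of the four terms in the bracket of \eqref{R} is at most
$\vartheta/8$. We also take $\kappa$ so small that \eqref{ap} gives
$\cN\leq\vartheta/2$. Then the first two bounds in \eqref{boot2} hold on
$[S,T]$ with $\vartheta/2$ in place of $\vartheta$. This includes the case
$T=S$. By continuity and Proposition \ref{local}, the solution exists and
satisfies \eqref{boot2} until $\alpha$ reaches $\kappa$. By \eqref{ric},
\[
\frac{c_1}2\log\frac TS\leq\frac1{\alpha(S)}-\frac1{\alpha(T)}
\leq2c_1\log\frac TS .
\]
Hence $\alpha$ reaches $\kappa$ at a finite time $T_\eps$, and
$\log T_\eps\approx\eps^{-1}$. Finally, Lemma \ref{detect} with
$f=U_1(T_\eps)$ and $Q=\kappa D$ gives
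$\kappa\lesssim\|\delta(T_\eps)\|_{L^\infty}+\vartheta\kappa$. The last term
is absorbed if $\vartheta$ was chosen small enough. Theorem \ref{T2} is
proved.\qed

\subsection{The proof of Theorem \ref{T3}}
By \eqref{F1} and \eqref{int}, the function $s^{1-\sigma}\|F(s)\|_{L^1}$ is
integrable on $[1,\infty)$. So $Q(\tau)$ has a limit $Q_\infty$. For fixed
$s$, we have $\widehat F(s,\zeta/\tau)\to\widehat F(s,0)$ and
$K(|\zeta|,s/\tau)\mathbf e\to\Gamma(|\zeta|)$ as $\tau\to\infty$, locally
uniformly in $\zeta$. Dominated convergence in \eqref{rep}, together with
\eqref{data}, gives
\begin{equation}\label{prof}
\tau^{5-\sigma}\cY_1(\tau,\zeta)\to-(\zeta\cdot Q_\infty\zeta)\Gamma_1(|\zeta|)
\qquad\text{locally uniformly.}
\end{equation}
The limit is the Fourier transform of $\frac2{5\sigma}Q_\infty:\nabla^2\Psi$.
By Lemma \ref{energy}, $\tau^{2-\sigma}H$ tends to $\cE-\sigma\tr Q_\infty$.
This limit is zero, because $\tau^{1-\sigma}|H|$ is integrable by \eqref{F1}
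and \eqref{int}.\qed

\subsection{The proof of Corollaries \ref{C1} and \ref{C2}}
Under the assumptions of Theorem \ref{T3}, Lemma \ref{detect} and
\eqref{prof} imply that
\begin{equation}\label{lower}
\liminf_{\tau\to\infty}\tau^{5-\sigma-3/p}\|\delta(\tau)\|_{L^p}
\gtrsim|Q_\infty|\gtrsim|\cE|\qquad\text{for }2\leq p\leq\infty .
\end{equation}

Let $2<\sigma<5$. Theorem \ref{T1} applies with $\mu=\frac52$, $r=1$ and
$\beta=\min(5-\sigma,\frac32)$. Since $2\beta>5-\sigma$, condition
\eqref{int} holds. The lower bound in Corollary \ref{C1} is then
\eqref{lower} with $p=\infty$. For the upper bound we use Theorem \ref{T1}
with $\mu=\frac52$, $r=\frac32$ and $\beta=a/(\frac43-\gamma)$, and then
\eqref{emb}. For these values, \eqref{beta} is equivalent to the two upper
bounds on $a$. The choice $a=6-5\gamma$ is allowed exactly when
$\gamma>31/27$.

Finally, let $\sigma\geq5$ and $\cE\neq0$, and suppose that \eqref{int}
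holds. Then \eqref{lower} with $p=2$ gives
$\tau^{4-\sigma}\cL^2\gtrsim\cE^2\tau^{\sigma-6}$ for large $\tau$. This
function is not integrable, which contradicts \eqref{int} and proves
Corollary \ref{C2}.\qed

\end{document}
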